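\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}
\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}[section]
 \newtheorem{main-theorem}{Main Theorem}
 \newtheorem{lemma}[theorem]{Lemma}
 \newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
 \newtheorem{problem}[theorem]{Problem}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\title{Minimal surfaces which have \\ a prescribed genus and prescribed ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the genera and the multiplicities of ends which occur for complete orientable minimal surfaces of finite total curvature in $\R^3$. Apart from a parity condition, the only obstructions are the uniqueness theorems for the plane and the catenoid. In particular, two-ended surfaces of least total absolute curvature exist in every genus, with each of the three possible configurations of ends. We also obtain surfaces of every genus with any even number $n\ge4$ of planar ends.
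\end{abstract}

\section{Introduction}\label{sec:intro}

The total curvature of a complete minimal surface in Euclidean space, when finite, is determined by the genus and by the multiplicities of the ends. One would like to know which values of these invariants occur, and in particular how small the total absolute curvature can be for a given topology. We answer both questions for orientable surfaces.

All surfaces are connected and orientable unless otherwise stated. We use the representation formula in its spinor form.

\begin{theorem}[Weierstrass representation \cite{O,KS}]\label{th:w-rep}
Let $s_1,s_2$ be holomorphic sections, without common zeros, of a square root of the canonical bundle of a Riemann surface $M$. Put
\[
\Phi=\bigl(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\bigr).
\]
If
\begin{equation}\label{eq:period}\tag{P}
\Re\oint_c\Phi=0\quad\text{for every closed curve $c$ in $M$},
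\end{equation}
then $f=\Re\int\Phi:M\to\R^3$ is a conformal minimal immersion with Gauss map $g=s_2/s_1$.
\end{theorem}

\begin{theorem}[\cite{O,JM}]\label{th:oss}
The immersion $f$ is complete and of finite total curvature if and only if $M=\overline M_\gamma\setminus\{p_1,\dots,p_n\}$, where $\overline M_\gamma$ is compact of genus $\gamma$, and $\Phi$ has a pole of order $d_i+1\ge2$ at each $p_i$. The total absolute curvature is then $4\pi\deg(g)$, where
\begin{equation}\label{eq:JM}
\deg(g)=\gamma-1+m,\qquad 2m=\sum_{i=1}^n(d_i+1).
\end{equation}
\end{theorem}

We call $d_i$ the \emph{multiplicity} of the end $p_i$, and $(d_1,\dots,d_n)$ the \emph{type} of $f$. An end is embedded exactly when $d_i=1$. It is then \emph{planar} if $\Phi$ has no residue at $p_i$, and \emph{catenoidal} otherwise. By \eqref{eq:JM}, the sum $\sum(d_i+1)$ is even. Two further restrictions are classical.

\begin{theorem}[\cite{Sc}, {\cite[Remark 2.2]{HK}}]\label{th:schoen}
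A complete minimal surface of finite total curvature is a plane if its type is $(1)$, and a catenoid if its type is $(1,1)$.
\end{theorem}

For $n=1$, the next type is $(3)$. It was realized in genus $1$ and $2$ by Chen and Gackstatter \cite{CG}, and in every genus by Sato \cite{Sa} and by Weber and Wolf \cite{WW1}. For $n\ge3$, many surfaces with embedded ends are known; see, for example, \cite{JM,HM,BR,WW2,Y,T}.

For $n=2$, a surface other than the catenoid has $\deg(g)\ge\gamma+2$. Equality leaves three configurations of ends:
\begin{enumerate}
\item[(I)] type $(1,3)$ with a catenoidal end;
\item[(II)] type $(1,3)$ with a planar end;
\item[(III)] type $(2,2)$.
\end{enumerate}
Genus $0$ was classified by L\'opez \cite{L}. Fujimori and Shoda \cite{FS} constructed (I) and (II) for $\gamma=1$ and (III) for even $\gamma$, and asked whether equality is attained in every genus. Bardhan, Biswas, Fujimori and Kumar \cite{BBFK} answered this by constructing (I) for all $\gamma\geq1$, following numerical work of Weber. To our knowledge, (II) for $\gamma\ge2$ and (III) for odd $\gamma$ have remained open. These are instances of the following problem.

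\begin{problem}\label{prob}
For which $\gamma$ and $(d_1,\dots,d_n)$ is there a complete minimal surface of finite total curvature with genus $\gamma$ and type $(d_1,\dots,d_n)$?
\end{problem}

Our first result solves it.

\begin{main-theorem}\label{main1}
Let $\gamma\ge0$ and $d_1,\dots,d_n\ge1$ be integers. A complete conformal minimal immersion of finite total curvature with genus $\gamma$ and type $(d_1,\dots,d_n)$ exists if and only if
\begin{enumerate}
\item[\rm(1)] $\sum_i(d_i+1)$ is even, and
\item[\rm(2)] $\gamma=0$ in case the type is $(1)$ or $(1,1)$.
\end{enumerate}
\end{main-theorem}

Thus, for genus $\gamma\ge1$ and $n$ ends, the least total absolute curvature is $4\pi(\gamma+n)$ if $n\le2$ and $4\pi(\gamma+n-1)$ if $n\ge3$. Every larger multiple of $4\pi$ also occurs.

The necessity of (1) and (2) was explained above. Sufficiency follows from the plane, the catenoid and our second result, which also controls the shape of the embedded ends.

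\begin{main-theorem}\label{main2}
Let $\gamma\ge0$, and suppose that $\sum_i(d_i+1)$ is even. In each of the following cases there is a complete conformal minimal immersion of finite total curvature with genus $\gamma$, type $(d_1,\dots,d_n)$, and ends as described.
\begin{enumerate}
\item[\rm(a)] Some $d_i$ is at least $2$. Each embedded end is prescribed arbitrarily to be planar or catenoidal.
\item[\rm(b)] All $d_i$ equal $1$ and $n\ge3$. All ends are catenoidal.
\item[\rm(c)] All $d_i$ equal $1$ and $n\ge4$ is even. All ends are planar.
\end{enumerate}
\end{main-theorem}

By (a), each of (I), (II) and (III) occurs in every genus. Concerning (c), spheres with an even number $n\geq4$ of planar ends and tori with four planar ends are known; see \cite{Br,KS} and the references there. Higher genus was left open in \cite{KS}. By \cite{Br}, inverting the surfaces in (c) gives closed Willmore surfaces of every genus with energy $4\pi n$.

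All our surfaces are obtained by splitting the end of a surface of type $(3)$ into $n$ nearby ends. The periods along the handles are closed by a mapping degree argument, which does not require the original surface to be nondegenerate. The conditions at the new ends reduce to a problem about two polynomials, independent of the genus.

The symmetric data of type $(3)$ are those of \cite{Sa,WW1}, and Sato also treats their period problem topologically. We give a direct proof of the degree statement that we need. Applying the implicit function theorem to degenerate Weierstrass data follows the approach of Traizet \cite{T}. Jacobi fields are studied on the compactification as in \cite{MR}. The linear condition for planar ends and the associated skew-symmetric matrix are taken from Kusner and Schmitt \cite{KS}. Adding a catenoidal end through a small neck is in the spirit of \cite{Y}.

Section~\ref{sec:one} studies the data of type $(3)$ and their deformations. Section~\ref{sec:split} splits the end. The surfaces of Main Theorem~\ref{main2} are constructed in Section~\ref{sec:examples}, and Section~\ref{sec:remaining} lists some questions that we leave open.

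\section{Surfaces with one end}\label{sec:one}

We will use the following standard fact twice. For a smooth family of holomorphic line bundles of degree $\gamma-1$ on closed Riemann surfaces of genus $\gamma$, the condition $H^0=0$ is open. Where it holds, $H^1=0$ as well, and the inverse of $\bar\partial$ depends smoothly on the parameters.

\subsection{Symmetry}

Let $\gamma\ge1$. For $\lambda\in\R_{>0}^{2\gamma}$, put $t_0=0$, $t_j=t_{j-1}+\lambda_j$ and $I_j=(t_{j-1},t_j)$. Let $\Sigma=\Sigma_\lambda$ be the compact Riemann surface of genus $\gamma$ given by
\[
w^2=R(x):=\frac{(x-t_0)(x-t_2)\cdots(x-t_{2\gamma})}{(x-t_1)(x-t_3)\cdots(x-t_{2\gamma-1})}.
\]
The zeros and poles of $R$ interlace, so $\Im R(x)>0$ when $\Im x>0$. At the point $p$ over $x=\infty$ we use the coordinate $z$ with $x=z^{-2}$ and $w=z^{-1}(1+O(z^2))$.

The form $-dx/(2w)$ has double zeros at the $t_j$ with $j$ odd, and a double pole at $p$. It is therefore the square of a meromorphic section $s_2$ of a spin bundle $S$. Put $s_1=ws_2$. Then $s_1,s_2$ are holomorphic away from $p$ and have no common zeros. Moreover $g=1/w$, $s_1s_2=-dx/2$, and, with a suitable sign,
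\begin{equation}\label{eq:polar}
s_1=(z^{-2}+O(1))\sqrt{dz},\qquad s_2=(z^{-1}+O(z))\sqrt{dz}.
\end{equation}

We have $H^0(S)=0$. Indeed, a holomorphic section is $(\varphi_0(x)+w\varphi_1(x))s_2$ with $\varphi_0,\varphi_1$ rational. Both $\varphi_0$ and $w\varphi_1$ vanish at $p$ and have at most simple poles, at the $t_j$ with $j$ odd. This forces $\varphi_0$ and $\varphi_1$ to be polynomials, and then to be zero.

Let $\cB$ be the space of smooth Beltrami differentials on $\Sigma$ which vanish near $p$. For $\mu$ near $0$ in a finite-dimensional subspace of $\cB$, give $\Sigma$ the complex structure $\mu$ and continue the spin structure. The coordinate $z$ remains holomorphic near $p$, and there are unique sections $s_1,s_2$, holomorphic away from $p$, with the principal parts in \eqref{eq:polar}. Since $p$ is the only pole of $\Phi$, there is no residue. In particular the constant term of $s_2$ vanishes, so \eqref{eq:polar} holds as written. We define the period map
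\[
\Pi(\lambda,\mu)=[\Re\Phi]\in H:=H^1(\Sigma,\R^3)\cong\R^{6\gamma}.
\]

Let $K_j$ be the reflection of $\R^3$ which reverses the $j$-th coordinate, and set
\[
\kappa_1(x,w)=(\bar x,-\bar w),\qquad \kappa_2(x,w)=(\bar x,\bar w).
\]
These generate a group $G\cong\mathbb Z_2^2$. It acts on $\cB$ and on quadratic differentials by pull-back followed by complex conjugation, and on $H$ by $K_j\kappa_j^*$. For a real representation $W$ of $G$, write $W=W^+\oplus W^-$, where $W^+$ is the invariant part and $W^-$ is the sum of the other three isotypic components. Finally, put
\[
l_j^\pm=\int_{I_j}|R(x)|^{\pm1/2}\,dx\qquad(1\le j\le2\gamma).
\]

\begin{lemma}[Symmetries of the period map]\label{lm:sym}
The map $\mu\mapsto\Pi(\lambda,\mu)$ is $G$-equivariant. The space $H^+$ has dimension $2\gamma$, and in suitable linear coordinates on it,
\[
\Pi(\lambda,0)=(l_j^+-l_j^-)_{j=1}^{2\gamma}\in H^+.
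\]
\end{lemma}

\begin{proof}
The maps $\kappa_1,\kappa_2$ preserve the spin structure and act near $p$ by $z\mapsto-\bar z$ and $z\mapsto\bar z$. They transform the principal parts \eqref{eq:polar} into $\pm i(z^{-2},-z^{-1})\sqrt{dz}$ and $\pm(z^{-2},z^{-1})\sqrt{dz}$, respectively. By uniqueness, the form $\Phi$ belonging to $\kappa_j\cdot\mu$ is $K_j\overline{\kappa_j^*\Phi}$. This proves equivariance.

The cycles $c_j$ lying over the closures of the $I_j$ form a basis of $H_1(\Sigma,\R)$. If $w$ is real over $I_j$, then $c_j$ is fixed by $\kappa_2$ and reversed by $\kappa_1$; otherwise the roles are exchanged. Hence a class is invariant exactly when its value on each $c_j$ is a multiple of $e_1$ in the first case, and of $e_2$ in the second. For $\Re\Phi$ this multiple is $\pm(l_j^+-l_j^-)$.
\end{proof}

\subsection{The symmetric periods}

\begin{lemma}\label{lm:degree}
The map $\lambda\mapsto(l_j^+-l_j^-)_j$ has a compact zero set in $\R_{>0}^{2\gamma}$. Its degree with respect to $0$ is $\pm1$ on every sufficiently large compact domain.
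\end{lemma}

\begin{proof}
For a positive function $\rho$ on an interval $I$, put
\[
\Lambda(\rho;I)=\log\int_I\rho^{1/2}dx-\log\int_I\rho^{-1/2}dx.
\]
This is increasing in $\rho$, and satisfies $\Lambda(c\rho;I)=\Lambda(\rho;I)+\log c$ and $\Lambda(1/\rho;I)=-\Lambda(\rho;I)$. Since $\Lambda_j:=\Lambda(|R|;I_j)$ has the sign of $l_j^+-l_j^-$, we may replace our map by $(\Lambda_j)_j$. After a linear change, we may replace it by $(\Lambda_1,D_1,\dots,D_{2\gamma-1})$, where
\[
D_j=(-1)^{j+1}(\Lambda_j-\Lambda_{j+1}).
\]
Multiplying $\lambda$ by $e^\tau$ adds $\tau$ to every $\Lambda_j$. So we first study the $D_j$ on the open simplex $\Delta=\{\sum\lambda_j=1\}$.

We claim that, for each $a>0$, we have $D_j>0$ whenever $\lambda_{j+1}\ge a$ and $\lambda_j$ is small enough, uniformly in the other variables. Translate so that $t_j=0$, and write
\[
\rho:=|R|^{(-1)^{j+1}}=\frac{|x+\lambda_j|}{|x|}\,h(x),\qquad
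D_j=\Lambda(\rho;I_j)-\Lambda(\rho;I_{j+1}).
\]
On $(t_{j-1},t_{j+1})$ we have
\[
-\frac{h'}{h}=\Bigl(\frac1{x-t_{j-2}}-\frac1{x-t_{j-3}}+\cdots\Bigr)
+\Bigl(\frac1{t_{j+1}-x}-\frac1{t_{j+2}-x}+\cdots\Bigr).
\]
Both brackets are alternating sums with decreasing terms, so both are nonnegative. They contain $2\gamma-1$ terms in all. Hence one of them has an odd number of terms, and is at least its last term, which is at least $1$. Therefore $h\ge h(0)$ on $I_j$ and $h\le h(0)e^{-x}$ on $I_{j+1}$. By symmetry about the midpoint of $I_j$, we have $\Lambda(|x+\lambda_j|/|x|;I_j)=0$. It follows that
\[
D_j\ge-\Lambda\bigl((1+\lambda_j/x)e^{-x};(0,\lambda_{j+1})\bigr).
\]
As $\lambda_j\to0$, the right side tends to $-\Lambda(e^{-x};(0,\lambda_{j+1}))>0$, uniformly for $a\le\lambda_{j+1}\le1$. This proves the claim. Reflecting the $x$-axis shows that $D_j<0$ when $\lambda_j\ge a$ and $\lambda_{j+1}$ is small.

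At each boundary point of $\Delta$, some zero coordinate is adjacent to a positive one. So, outside a compact subset of $\Delta$, there is always a $j$ with $D_j\cdot(\lambda_{j+1}-\lambda_j)>0$. Consequently the homotopy
\[
(\tau,\lambda)\longmapsto\Bigl(\tau+s\Lambda_1(\lambda),\ \bigl(sD_j(\lambda)+(1-s)(\lambda_{j+1}-\lambda_j)\bigr)_j\Bigr),\qquad 0\le s\le1,
\]
has a compact zero set in $\R\times\Delta$. For $s=1$ it is our map. For $s=0$ it is the restriction of an affine isomorphism which vanishes at a point of $\R\times\Delta$.
\end{proof}

\subsection{The non-symmetric periods}

Let $d\Pi:\cB\to H$ be the derivative of $\Pi(\lambda,\cdot)$ at $\mu=0$.

\begin{lemma}\label{lm:onto}
For every $\lambda$, we have $d\Pi(\cB^-)=H^-$.
\end{lemma}

\begin{proof}
Let $\cQ$ be the space of quadratic differentials which are holomorphic on $\Sigma\setminus\{p\}$ and have at most a triple pole at $p$. By the Riemann--Roch theorem, $\dim_\R\cQ=6\gamma$. The elements of $\cQ^+$ are $\varphi(x)\,dx^2/\prod_j(x-t_j)$, with $\varphi$ a real polynomial of degree at most $2\gamma-1$. Hence $\dim\cQ^-=4\gamma=\dim H^-$.

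The pairing $\Re\int_\Sigma\mu\psi$ of $\cB$ with $\cQ$ is $G$-invariant, and no $\psi\ne0$ annihilates $\cB$. So it maps $\cB^-$ onto the dual of $\cQ^-$. It is therefore enough to show that every $\mu\in\cB^-$ with $d\Pi(\mu)=0$ annihilates $\cQ$, since then $d\Pi|_{\cB^-}$ has rank at least $4\gamma$. Splitting $\mu$ into isotypic components, we may assume that $\kappa_j\cdot\mu=-\mu$ for $j=1$ or $j=2$.

A dot denotes the derivative along $s\mu$ at $s=0$. Since $d\Pi(\mu)=0$, we have $\Re\dot\Phi=d\dot f$ for a single-valued map $\dot f:\Sigma\setminus\{p\}\to\R^3$. By equivariance, we can choose the additive constant so that $\dot f\circ\kappa_j=-K_j\dot f$. Let
\[
N=(2\Re g,\ 2\Im g,\ |g|^2-1)/(|g|^2+1),\qquad u=\dot f\cdot N.
\]
Locally, $\dot f$ is the velocity of a family of minimal immersions, so $u$ satisfies the conformally invariant Jacobi equation $\Delta u+|\nabla N|^2u=0$. Also $N\circ\kappa_j=K_jN$, so $u\circ\kappa_j=-u$.

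By \eqref{eq:polar}, $\dot s_1=O(1)$ and $\dot s_2=O(z)$ near $p$. As $\dot\Phi$ has no residue, $\dot f_1$ and $\dot f_2$ are $O(|z|^{-1})$, while $\dot f_3$ is bounded. Since $N_1,N_2=O(|z|)$, the function $u$ is bounded. It thus extends to a smooth solution on $\Sigma$.

Now $w^2$ is real only when $x$ is real or infinite. Hence $\{N_j=0\}$ is the fixed set of $\kappa_j$. The domain $\{N_j>0\}$ is connected, since it consists of two half-planes joined along intervals of the real axis. On this domain, $N_j$ is a positive solution of the Jacobi equation with zero boundary values, that is, a first Dirichlet eigenfunction. The first eigenvalue is simple, and the odd function $u$ vanishes on the boundary. So $u=cN_j$ on this domain, and by oddness on $\Sigma$.

Subtracting $ce_j$ from $\dot f$, we may assume that $\dot f$ is tangential: $\dot f=Xf_\zeta+\overline Xf_{\bar\zeta}$ in any local coordinate $\zeta$. Differentiating the conformality condition $(f_{\bar\zeta}-s\mu f_\zeta)^2=0$ gives $\mu=X_{\bar\zeta}$. Near $p$, the vector field $X$ is therefore holomorphic. It is $O(z^3)$, because $|\dot f|=O(|z|^{-1})$ and $|f_z|$ is comparable to $|z|^{-4}$. For $\psi\in\cQ$, the $(1,0)$-form $X\psi$ is then smooth on $\Sigma$, and Stokes' theorem gives $\int_\Sigma\mu\psi=0$.
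\end{proof}

\begin{theorem}\label{th:family}
For every $\gamma\ge0$ there are a compact domain $Y\subset\R^{6\gamma}$ and a smooth family $(\Sigma_y,S_y)_{y\in Y}$ of complex and spin structures on a closed surface of genus $\gamma$, having a common coordinate disc $U=\{|z|\le r\}$ centred at a point $p$, with the following properties.
\begin{enumerate}
\item[\rm(i)] $H^0(S_y)=0$.
\item[\rm(ii)] The sections $s_1,s_2$ determined by \eqref{eq:polar} have no common zeros, and $s_1$ has no zero in $U$.
\item[\rm(iii)] The period map $\Pi:Y\to\R^{6\gamma}$ has no zero on $\partial Y$ and has nonzero degree.
\end{enumerate}
For $\gamma=0$, the set $Y$ is a point and {\rm(iii)} is void.
\end{theorem}

\begin{proof}
For $\gamma=0$, take the sphere with $s_1=z^{-2}\sqrt{dz}$ and $s_2=z^{-1}\sqrt{dz}$.

Let $\gamma\ge1$, and let $\Omega$ be a ball in the coordinates $\log\lambda_j$ which is large enough for Lemma~\ref{lm:degree}. Trivialize the family $\Sigma_\lambda$ smoothly near $\Omega$, preserving the coordinate $z$ near $p$. The spaces $H^\pm$ are then independent of $\lambda$; write $\Pi=\Pi^++\Pi^-$ accordingly.

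By Lemma~\ref{lm:onto}, for each $\lambda$ there is a linear map $v\mapsto\mu_{\lambda,v}$ from $H^-$ to $\cB$ with $d\Pi^-(\mu_{\lambda,v})=v$. Surjectivity is an open condition, and right inverses form a convex set. Using a finite partition of unity, we can thus take $\mu_{\lambda,v}$ smooth in $\lambda\in\Omega$ and zero on a fixed disc $U$. Uniformly on $\Omega$,
\[
\Pi^+(\lambda,\mu_{\lambda,v})=\Pi(\lambda,0)+O(|v|),\qquad
\Pi^-(\lambda,\mu_{\lambda,v})=v+O(|v|^2).
\]
Put $Y=\Omega\times\{|v|\le\delta\}$. For small $\delta$, the linear homotopy from this map to $(\Pi(\lambda,0),v)$ has no zero on $\partial Y$, so (iii) follows from Lemmas~\ref{lm:sym} and~\ref{lm:degree}. Properties (i) and (ii) hold by continuity once $\delta$ and $r$ are small.
\end{proof}

\section{Splitting the end}\label{sec:split}

Fix $\gamma$ and a type $(d_1,\dots,d_n)$ with $2m=\sum(d_i+1)\ge4$. Let $\cP_k$ be the space of complex polynomials of degree at most $k$. Let $\C^n_0$ and $\R^n_0$ be the spaces of vectors whose entries have sum zero. For distinct points $q=(q_1,\dots,q_n)$ in $\C$, and functions $\varphi,\psi$ holomorphic near them, put
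\[
Q(\xi)=\prod_{i=1}^n(\xi-q_i)^{d_i+1},\qquad
\langle\varphi,\psi\rangle=\Bigl(\Res_{q_i}\frac{\varphi\psi}{Q}\,d\xi\Bigr)_{i=1}^n.
\]
If $\varphi,\psi\in\cP_{m-1}$, then $\langle\varphi,\psi\rangle\in\C^n_0$. When $d_i=1$, we write
\[
\frac{\varphi}{\sqrt Q}=\frac{r_i(\varphi)}{\xi-q_i}+\ell_i(\varphi)+O(\xi-q_i)
\]
for a fixed local branch of $\sqrt Q$, so that
\begin{equation}\label{eq:rl}
\langle\varphi,\psi\rangle_i=r_i(\varphi)\ell_i(\psi)+r_i(\psi)\ell_i(\varphi).
\end{equation}
A triple $(q,\alpha,\beta)$ is \emph{admissible} if $\alpha$ and $\beta$ are coprime monic polynomials of degrees $m-2$ and $m-1$.

We place the ends at the points $p_i\in U$ with $z=\eps q_i$, where $\eps$ is small and real, and $q$ ranges over a compact set. The polynomial $Q_\eps(z)=\prod(z-\eps q_i)^{d_i+1}$ has a single-valued square root, close to $z^m$, on the annulus $r/2\le|z|\le r$. Define a line bundle $L$ on $\Sigma_y$ as follows. A section of $L$ is a section $\sigma$ of $S_y$ outside $\{|z|\le r/2\}$, together with a function $A$ on $U$, such that $\sigma=A\sqrt{dz}/\sqrt{Q_\eps}$ on the annulus. The product of two holomorphic sections is a meromorphic $1$-form on $\Sigma_y$. It is holomorphic outside $U$, and equals $AA'dz/Q_\eps$ on $U$. Away from the $p_i$, the bundle $L$ is a square root of the canonical bundle.

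For $\eps=0$ we have $L(-mp)=S_y$. So $H^0$ and $H^1$ of $L(-mp)$ vanish for all small $\eps$ and all $y\in Y$. Each $a\in\cP_{m-1}$ therefore determines a unique holomorphic section of $L$ with
\[
A(z)=a(z)+z^mE[a](z).
\]
Here $E[a]$ is holomorphic on $U$ and linear in $a$. Both $E[a]$ and the section depend smoothly on $(y,\eps,q)$.

Given $\varphi\in\cP_{m-1}$, take $a(z)=\eps^{m-1}\varphi(z/\eps)$ and put
\[
\varphi^\eps(\xi)=\eps^{1-m}A(\eps\xi)=\varphi(\xi)+\eps\,\xi^mE[a](\eps\xi).
\]
Since $a$ is polynomial in $\eps$, the function $\varphi^\eps$ is smooth in all parameters, including at $\eps=0$, where it equals $\varphi$. The residue theorem on $\Sigma_y$ gives
\begin{equation}\label{eq:sumzero}
\langle\varphi^\eps,\psi^\eps\rangle\in\C^n_0\qquad(\varphi,\psi\in\cP_{m-1}).
\end{equation}

For an admissible triple, let $\sigma_1$ and $\sigma_2$ be the sections of $L$ determined by $\eps^{m-2}\alpha(z/\eps)$ and $\eps^{m-1}\beta(z/\eps)$. In the coordinate $\xi=z/\eps$,
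\[
\sigma_1^2=\eps^{-3}\frac{(\alpha^\eps)^2}{Q}d\xi,\qquad
\sigma_1\sigma_2=\eps^{-2}\frac{\alpha^\eps\beta^\eps}{Q}d\xi,\qquad
\sigma_2^2=\eps^{-1}\frac{(\beta^\eps)^2}{Q}d\xi.
\]
Condition \eqref{eq:period} around the ends says that the residues of $\Phi$ are real. For $(\sigma_1,\sigma_2)$ this reads
\begin{equation}\label{eq:res}
\langle\alpha^\eps,\alpha^\eps\rangle+\eps^2\,\overline{\langle\beta^\eps,\beta^\eps\rangle}=0,\qquad
\Im\langle\alpha^\eps,\beta^\eps\rangle=0.
\end{equation}

\begin{theorem}\label{th:split}
Suppose that, for each small $\eps>0$, the system \eqref{eq:res} has a solution $(q,\alpha,\beta)$ depending continuously on $y\in Y$. Suppose that these solutions converge to a fixed admissible triple as $\eps\to0$, uniformly on $Y$. Then for each small $\eps>0$ there is a $y\in Y$ for which $(\sigma_1,\sigma_2)$ defines a complete conformal minimal immersion of finite total curvature, with genus $\gamma$ and type $(d_1,\dots,d_n)$.
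\end{theorem}

\begin{proof}
As $\eps\to0$, the polynomials defining $\sigma_1$ and $\sigma_2$ tend to $z^{m-2}$ and $z^{m-1}$. Hence $\sigma_j\to s_j$ outside $\{|z|\le r/2\}$, uniformly in $y$. Choose a homology basis of the closed surface outside $U$. The real periods of the new form $\Phi$ along this basis are continuous in $y$ and converge uniformly to $\Pi(y)$. By Theorem~\ref{th:family}(iii), they vanish at some $y$. Together with \eqref{eq:res}, this gives \eqref{eq:period}.

By Theorem~\ref{th:family}(ii), $\sigma_1$ and $\sigma_2$ have no common zeros outside $U$. On $U$, the function $A$ representing $\sigma_1$ tends to $z^{m-2}$ times a function without zeros. So it has exactly $m-2$ zeros in $U$. Since $\alpha^\eps$ converges locally uniformly to the limiting $\alpha$, all these zeros have the form $\eps\xi$ with $\xi$ close to a zero of that polynomial. By coprimality, $\beta^\eps(\xi)\neq0$ there.

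Thus $\sigma_1,\sigma_2$ have no common zeros as sections of $L$. In particular $\Phi$ has a pole of order exactly $d_i+1$ at $p_i$. Theorems~\ref{th:w-rep} and~\ref{th:oss} complete the proof.
\end{proof}

We will verify the hypothesis by the implicit function theorem. At $\eps=0$ our equations do not involve $y$. If they define a submersion at a solution, we restrict the unknowns to a slice on which the differential is invertible. The compactness of $Y$ then gives solutions as in Theorem~\ref{th:split}.

\section{Construction of surfaces for Main Theorem~\ref{main2}}\label{sec:examples}

\subsection{The case of two ends}

For $\alpha\in\cP_{m-1}$, define $T_\alpha:\cP_{m-1}\to\C^n_0$ by $T_\alpha\varphi=\langle\alpha,\varphi\rangle$. The following criterion holds for any number of ends.

\begin{lemma}\label{lm:crit}
Suppose that some $d_i\ge2$, and that an admissible triple satisfies
\[
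\langle\alpha,\alpha\rangle=\langle\alpha,\beta\rangle=0,\qquad
T_\alpha(\cP_{m-3})=\C^n_0,\qquad \alpha(q_i)\ne0\ \text{ for all }i.
\]
Then Main Theorem~{\rm\ref{main2}(a)} holds for this type and every genus.
\end{lemma}

\begin{proof}
Choose $c\in\R^n_0$ with $c_i=0$ at the embedded ends which are to be planar, and $c_i\ne0$ at the other embedded ends. This is possible because there is an end which is not embedded. Keeping $q$ fixed, consider
\[
\langle\alpha^\eps,\alpha^\eps\rangle+\eps^2\,\overline{\langle\beta^\eps,\beta^\eps\rangle}=0,\qquad
\langle\alpha^\eps,\beta^\eps\rangle-\eps c=0.
\]
By \eqref{eq:sumzero}, the left sides lie in $\C_0^n$. At $\eps=0$, the differential in $(\alpha,\beta)$ is block triangular. Its diagonal blocks are $2T_\alpha|_{\cP_{m-3}}$ and $T_\alpha|_{\cP_{m-2}}$, so it is onto. Hence Theorem~\ref{th:split} applies.

An embedded end with $c_i\neq0$ is catenoidal. If $c_i=0$, put $k=r_i(\beta^\eps)/r_i(\alpha^\eps)$, which is bounded as $\eps\to0$. By \eqref{eq:rl}, $\ell_i(\beta^\eps)=-k\ell_i(\alpha^\eps)$, and so $\langle\beta^\eps,\beta^\eps\rangle_i=-k^2\langle\alpha^\eps,\alpha^\eps\rangle_i$. Since $\eps|k|<1$, the first equation forces both residues to vanish. This end is planar.
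\end{proof}

\begin{corollary}\label{co:two}
For every $\gamma\ge0$ and each of {\rm(I)}, {\rm(II)}, {\rm(III)}, there is a complete minimal surface of genus $\gamma$ with this configuration of ends. Its total absolute curvature is $4\pi(\gamma+2)$.
\end{corollary}

\begin{proof}
Here $m=3$. Apply Lemma~\ref{lm:crit} to the following data, with $q_1=1$.
\begin{center}
\begin{tabular}{|c||c|c|c|c|}\hline
type & $Q$ & $\alpha$ & $\beta$ & $\langle\alpha,1\rangle_1$\\ \hline\hline
$(1,3)$ & $(\xi-1)^2\xi^4$ & $\xi-1/2$ & $\xi^2$ & $-1$\\ \hline
$(2,2)$ & $(\xi^2-1)^3$ & $\xi+1/\sqrt3$ & $\xi^2+1/3$ & $\sqrt3/16$\\ \hline
\end{tabular}
\end{center}
For the first row, the residue of $\varphi/Q$ at $1$ is $\varphi'(1)-4\varphi(1)$. For the second, use
\begin{equation}\label{eq:res22}
\Res_{\pm1}\frac{\xi^k\,d\xi}{(\xi^2-1)^3}=(\pm1)^{k+1}\frac{(k-1)(k-3)}{16}.
\end{equation}
In both cases $\langle\alpha,\alpha\rangle=\langle\alpha,\beta\rangle=0$.
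\end{proof}

\subsection{The case that some end is not embedded}

In this subsection we regard $\cP_{m-1}$ as the space of sections of $\mathcal O(m-1)$ on the Riemann sphere, so that a polynomial of lower degree vanishes at $\infty$. A subspace is \emph{free} if its elements have no common zero. We call $\alpha\in\cP_{m-1}$ \emph{regular} if
\[
\langle\alpha,\alpha\rangle=0,\qquad T_\alpha\ \text{is onto},\qquad \ker T_\alpha\ \text{is free}.
\]
This notion is unaffected by M\"obius changes of $\xi$ and by rescaling $\alpha$ or $Q$. A type is \emph{regular} if it has a regular $\alpha$ for some choice of $q$.

\begin{lemma}\label{lm:normal}
A regular type has an admissible triple as in Lemma~{\rm\ref{lm:crit}}.
\end{lemma}

\begin{proof}
Near a regular $\alpha$, the set $\{\langle\alpha,\alpha\rangle=0\}$ is a complex manifold of regular elements, with tangent space $\ker T_\alpha$. Choose $\beta\in\ker T_\alpha$ having no zero in common with $\alpha$, and a holomorphic curve $\alpha_s=\alpha+s\beta+O(s^2)$ in this manifold. Near a zero $\xi_0$ of $\alpha$ of order $k$, the equation $\alpha_s(\xi)=0$ takes the form $s=c(\xi-\xi_0)^k+\cdots$ with $c\ne0$. So for small $s\ne0$ the zeros of $\alpha_s$ are simple and differ from the $q_i$.

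Replace $\alpha$ by $\alpha_s$, and choose $\beta$ again. Move one zero of $\alpha$ to $\infty$. Then $\deg\alpha=m-2$ and $\deg\beta=m-1$, and we make both monic. As $\cP_{m-1}=\cP_{m-3}\oplus\C\alpha\oplus\C\beta$, the restriction of $T_\alpha$ to $\cP_{m-3}$ is onto.
\end{proof}

\begin{lemma}\label{lm:base}
The types $(3,1,\dots,1)$ and $(2,2,1,\dots,1)$ are regular, for any number $k\ge0$ of embedded ends.
\end{lemma}

\begin{proof}
Let $V\subset\cP_{m-1}$ be the common kernel of the $\ell_i$ at the embedded ends. We first show by induction on $k$ that, for suitable $q$:
\begin{enumerate}
\item[$(*)$] $V$ is free and has dimension $m-k$. For the second type, taking $2$-jets at the double end $q_1$ is an isomorphism $V\to\C^3$.
\end{enumerate}
For $k=0$ we have $V=\cP_1$ or $\cP_2$, and $(*)$ is clear.

Assume $(*)$ for $k$. Translate so that $0$ is the triple end, or the double end $q_2$. Then $Q$ vanishes at $0$ to order $e=4$ or $e=3$. Add an embedded end at a small $t\ne0$, replacing $Q$ by $(\xi-t)^2Q$. The old conditions on $F\in\cP_m$ become $\ell_i(F/(\xi-t))=0$. The $\ell_i$ are independent on $\cP_{m-1}$, so there is a solution $\theta_t=1+(\xi-t)\chi_t$, with $\chi_t\in\cP_{m-1}$ holomorphic in $t$ near $0$. The general solution is $F=(\xi-t)\varphi+b\theta_t$, with $\varphi\in V$ and $b\in\C$.

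The new condition is $(F/\sqrt Q)'(t)=0$, that is, $\varphi(t)=b\,(e/(2t)+O(1))$. Hence the new space has the same dimension as $V$, and consists of the polynomials
\[
\varphi_t=(\xi-t)\varphi+\frac{2t}{e}\,\varphi(t)\,(1+O(t))\,\theta_t\qquad(\varphi\in V).
\]
As $t\to0$ we have $\varphi_t\to\xi\varphi$, so the condition on jets at $q_1$ persists. If $\varphi=\xi^j+O(\xi^{j+1})$, then
\[
t^{-j-1}\varphi_t(t\eta)\longrightarrow(\eta-1)\eta^j+2/e.
\]
Choose $\varphi,\psi\in V$ without common zeros, with $\varphi(0)=1$ and $\psi=\xi^j+O(\xi^{j+1})$ for some $j\ge1$. All but one of the zeros of $\varphi_t$ are close to zeros of $\varphi$, and $\psi_t$ does not vanish at them. The remaining zero is $t(\eta_0+o(1))$, where $\eta_0=1-2/e\in(0,1)$. There $t^{-j-1}\psi_t$ tends to $(2/e)(1-\eta_0^j)\ne0$. So the new space is free, and $(*)$ follows.

Suppose now that $\alpha\in V$ does not vanish at any embedded end. By \eqref{eq:rl}, the components of $T_\alpha\varphi$ at the embedded ends all vanish exactly when $\varphi\in V$. For the first type, this gives $\ker T_\alpha=V$. Then $T_\alpha$ has rank $k=n-1$, and $\alpha$ is regular.

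For the second type, put $B(\varphi,\psi)=\langle\varphi,\psi\rangle_1$ on $V$. Then
\[
\ker T_\alpha=\alpha^\perp:=\{\varphi\in V: B(\alpha,\varphi)=0\}.
\]
With $\zeta=\xi-q_1$, write $\varphi/\sqrt{Q/\zeta^3}=\varphi_0+\varphi_1\zeta+\varphi_2\zeta^2+O(\zeta^3)$. By $(*)$, the $\varphi_j$ are coordinates on $V$, and $B(\varphi,\varphi)=\varphi_1^2+2\varphi_0\varphi_2$. So $B$ is nondegenerate, and $T_\alpha$ has rank $k+1=n-1$.

It remains to choose $\alpha$ on the smooth conic $B(\alpha,\alpha)=0$ so that $\alpha^\perp$ is free. If $\alpha^\perp$ has a common zero, then evaluation at that point is proportional to $B(\alpha,\cdot)$. It is therefore isotropic for the dual form of $B$. Near $q_1$, evaluation is proportional to $(1,\zeta,\zeta^2)+O(\zeta^3)$, on which the dual form equals $3\zeta^2+O(\zeta^3)$. Hence only finitely many points of the sphere have isotropic evaluation, and each excludes one point of the conic. The requirement that $\alpha$ not vanish at the embedded ends excludes finitely many more. Any other point of the conic is regular.
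\end{proof}

\begin{lemma}\label{lm:steps}
A regular type remains regular if {\rm(1)} one $d_i$ is increased by $2$, or {\rm(2)} two ends of multiplicity $2$ are added.
\end{lemma}

\begin{proof}
Let $\alpha$ be regular.

(1) Replace $Q$ by $(\xi-q_i)^2Q$ and $\alpha$ by $\alpha'=(\xi-q_i)\alpha$. Then $T_{\alpha'}((\xi-q_i)\varphi)=T_\alpha\varphi$. So $T_{\alpha'}$ is already onto on the hyperplane of polynomials vanishing at $q_i$. Its kernel therefore contains a polynomial which does not vanish at $q_i$. It also contains $(\xi-q_i)\ker T_\alpha$, so it is free.

(2) After a translation and a rescaling, we may assume $\alpha(0)=Q(0)=1$. Replace $Q$ by $(\xi^2-t^2)^3Q$, with $t\neq0$ small. Write the elements of $\cP_{m+2}$ uniquely as
\[
F=\xi^3a(\xi)+t^3u(\xi/t),\qquad a\in\cP_{m-1},\quad u(\eta)=u_0+u_1\eta+u_2\eta^2.
\]
Consider the residues of $F^2d\xi/((\xi^2-t^2)^3Q)$ at $q_1,\dots,q_{n-1}$, and $t^{-1}$ times its residues at $\pm t$. These $n+1$ functions of $(a,u,t)$ extend holomorphically to $t=0$, where they become
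\[
\langle a,a\rangle_i\quad(i<n),\qquad
\Res_{\pm1}\frac{(a(0)\eta^3+u(\eta))^2}{(\eta^2-1)^3}\,d\eta.
\]
For $a=\alpha$, formula \eqref{eq:res22} shows that the last two equal
\[
u_2\pm\tfrac1{16}\bigl(3u_0^2-u_1^2-2u_0u_2+3u_2^2+6u_1+15\bigr).
\]
They vanish at $u^*=3\eta+\sqrt{-8}$. Their differential in $u$ at $u^*$ is onto $\C^2$, with kernel spanned by $\eta$. Thus the whole system is a submersion at $(\alpha,u^*)$. The kernel of its differential contains $(0,\eta)$. For each $\beta\in\ker T_\alpha$, it also contains a vector with first component $\beta$.

By the implicit function theorem, there are solutions $(a_t,u_t)\to(\alpha,u^*)$. The corresponding polynomials $F_t$ satisfy $\langle F_t,F_t\rangle=0$, and $T_{F_t}$ is onto. In the coordinates $(a,u)$, the kernel of $T_{F_t}$ converges to the kernel just described.

Of the zeros of $F_t$, there are $m-1$ close to the zeros of $\alpha$. If $\beta$ has no zero in common with $\alpha$, a kernel element whose first component is close to $\beta$ does not vanish at them. The other three zeros are $t\eta$, with $\eta$ close to a root of $\eta^3+3\eta+\sqrt{-8}$. These roots are nonzero, so a kernel element close to $(0,\eta)$ does not vanish there. Since $F_t\in\ker T_{F_t}$, this kernel is free.
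\end{proof}

\begin{proof}[Proof of Main Theorem~{\rm\ref{main2}(a)}]
By the parity condition, the number of even $d_i$ is even. If it is zero, then some $d_i\ge3$, and the type arises from $(3,1,\dots,1)$ by repeating operation (1) of Lemma~\ref{lm:steps}. Otherwise it arises from $(2,2,1,\dots,1)$ by operations (2) and (1). So the type is regular by Lemma~\ref{lm:base}, and Lemmas~\ref{lm:normal} and~\ref{lm:crit} apply.
\end{proof}

\subsection{The case that all ends are catenoidal}

Now all $d_i=1$, so $m=n$.

\begin{lemma}\label{lm:cat}
For every $n\ge3$ there is an admissible triple at which the map
\[
(q,\alpha,\beta)\longmapsto\bigl(\langle\alpha,\alpha\rangle,\ \Im\langle\alpha,\beta\rangle\bigr)\in\C^n_0\times\R^n_0,
\]
defined for monic $\alpha,\beta$, vanishes and is a submersion, and for which all entries of $\langle\alpha,\beta\rangle$ are nonzero.
\end{lemma}

\begin{proof}
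For $n=3$, take $Q=(\xi^3-1)^2$, $\alpha=\xi$ and $\beta=\xi^2-1$. We index the ends by the cube roots of unity $\omega$. Since $\Res_\omega\xi^kd\xi/Q=(k-2)\omega^{k+1}/9$, we get $\langle\alpha,\alpha\rangle=0$ and $\langle\alpha,\beta\rangle_\omega=(\omega+\bar\omega)/9\neq0$.

To first order in $c\in\C$, replacing $\alpha$ by $\alpha+c$ changes $\langle\alpha,\alpha\rangle_\omega$ by $-2c\omega^2/9$. Replacing $\xi^3-1$ by $\xi^3+c\xi-1$ changes it by $2c\omega/27$. These variations span $\C^3_0$. Replacing $\beta$ by $\beta+c$ leaves $\langle\alpha,\alpha\rangle$ unchanged and changes $\Im\langle\alpha,\beta\rangle_\omega$ by $-\Im(c\omega^2)/9$. These variations span $\R^3_0$.

Given a triple for $n$, choose $q_{n+1}$ with $\alpha(q_{n+1})Q(q_{n+1})\ne0$, and put
\[
Q'=(\xi-q_{n+1})^2Q,\qquad\alpha'=(\xi-q_{n+1})\alpha,\qquad\beta'=(\xi-q_{n+1})\beta.
\]
This solves the equations for $n+1$ ends, although $\alpha'$ and $\beta'$ have a common zero. Variations of $(q,\alpha,\beta)$ cover the old target and keep the residues at $q_{n+1}$ equal to zero. Since $r_{n+1}(\alpha')=0$ and $\ell_{n+1}(\alpha')\ne0$, formula \eqref{eq:rl} shows that adding a constant to $\alpha'$ varies $\langle\alpha',\alpha'\rangle_{n+1}$ freely. Adding a constant to $\beta'$ varies $\langle\alpha',\beta'\rangle_{n+1}$ freely, without changing $\langle\alpha',\alpha'\rangle$.

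So the map is a submersion even after we append the component $\Re\langle\alpha',\beta'\rangle_{n+1}$. Choose a nearby solution at which this component is nonzero. By \eqref{eq:rl}, it satisfies $r_{n+1}(\alpha')=0$ and $r_{n+1}(\beta')\ne0$. Thus the only zero of $\alpha'$ near $q_{n+1}$ is $q_{n+1}$ itself, and it is not a zero of $\beta'$. Coprimality at the other zeros, the submersion property and the nonvanishing of the old residues all persist.
\end{proof}

\begin{proof}[Proof of Main Theorem~{\rm\ref{main2}(b)}]
At $\eps=0$, the left side of \eqref{eq:res} is the map of Lemma~\ref{lm:cat}. So Theorem~\ref{th:split} applies. For small $\eps$ all entries of $\langle\alpha^\eps,\beta^\eps\rangle$ are nonzero, and all ends are catenoidal.
\end{proof}

\subsection{The case that all ends are planar}

\begin{proof}[Proof of Main Theorem~{\rm\ref{main2}(c)}]
Take $\sqrt Q=\prod(\xi-q_i)$. For small $\eps$, the numbers $r_i(\varphi^\eps)$ are linear coordinates on $\cP_{n-1}$. Define a matrix $W=W(y,\eps,q)$ by
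\[
\ell_i(\varphi^\eps)=\sum_jW_{ij}\,r_j(\varphi^\eps).
\]
By \eqref{eq:rl} and \eqref{eq:sumzero}, $W$ is skew-symmetric. At $\eps=0$ we have $\varphi/\sqrt Q=\sum r_j(\varphi)/(\xi-q_j)$, so $W_{ij}=1/(q_i-q_j)$ for $i\ne j$.

Let $\eps=0$, and let the $q_i$ be $0$ and the $(n-1)$-th roots of unity, with $q_1=1$. Then $\varphi\in\ker W$ exactly when $\varphi'(0)=0$ and $\xi\varphi'-(n/2)\varphi$ is divisible by $\xi^{n-1}-1$. Hence the kernel is the free subspace $V$ spanned by
\[
\varphi=\xi^{n/2},\qquad\psi=n\xi^{n-1}+n-2.
\]
The ratio $\psi/\varphi=n\xi^{n/2-1}+(n-2)\xi^{-n/2}$ has zero first derivative and nonzero second derivative at $q_1$. Make a M\"obius change of $\xi$ so that $\infty$ is neither an end nor a critical point of $\psi/\varphi$. The properties just listed are preserved, and now $V$ contains polynomials of degrees exactly $n-1$ and $n-2$.

Since $W$ has corank $2$, the derivative of its Pfaffian with respect to $q_1$ is a nonzero multiple of
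\[
\sum_{i,j}r_i(\varphi)\frac{\partial W_{ij}}{\partial q_1}r_j(\psi)
=\sum_{j\ne1}\frac{r_1(\psi)r_j(\varphi)-r_1(\varphi)r_j(\psi)}{(q_1-q_j)^2}
=\frac{r_1(\varphi)^2}{2}\Bigl(\frac\psi\varphi\Bigr)''(q_1)\ne0.
\]
The implicit function theorem gives $q_1=q_1(y,\eps)$ at which the Pfaffian vanishes. The corank of $W$ is then even and positive, and by semicontinuity it is at most $2$. So $\ker W$ is a plane which depends continuously on $(y,\eps)$ and tends to $V$.

Let $\alpha$ be its monic element of degree $n-2$. Let $\beta$ be its monic element of degree $n-1$ without a term in $\xi^{n-2}$. The limiting triple is admissible, because $V$ is free. By \eqref{eq:rl}, all residues of $\sigma_1^2$, $\sigma_1\sigma_2$ and $\sigma_2^2$ vanish. Thus \eqref{eq:res} holds, Theorem~\ref{th:split} applies, and all ends are planar.
\end{proof}

This completes the proofs of Main Theorems~\ref{main1} and~\ref{main2}.

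\section{Remaining problems}\label{sec:remaining}

\subsection{The case that all ends are embedded}

When all $d_i=1$, we have not determined which numbers of planar and catenoidal ends can be combined. Here there are further obstructions. Balancing of the flux excludes exactly one catenoidal end. There are no spheres with $3$, $5$ or $7$ ends, and no tori with $3$ ends, whose ends are all planar \cite{KS}. Our results say nothing about an odd number of ends, all planar, in higher genus.

\subsection{Non-orientable minimal surfaces}

Problem~\ref{prob} also makes sense for non-orientable surfaces. It then contains the question, recalled in \cite{FS}, whether $\deg(g)=\gamma+3$ can be attained when the orientable double cover has genus $\gamma\ge2$. Such a surface has a single end, so it cannot be obtained by splitting an end as in Section~\ref{sec:split}. We leave this question open.

\end{document}
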